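\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\title{Root systems and Halperin's conjecture\\ for biquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{te}{Theorem}
\newtheorem{lem}[te]{Lemma}
\newcommand{\bq}{/\!\!/}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
Given a biquotient $G\bq H$ of compact connected Lie groups of the same rank, we show that its rational cohomology has no nonzero derivation of negative degree. Thus Halperin's conjecture holds for all biquotients, which solves a problem of Belegradek and Kapovitch. For this we translate the freeness of the action into a condition on the Weyl group of $G$, and we describe how the simple factors of $H$ can act on those of $G$.
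\end{abstract}

\section{Introduction}

Let $G$ be a compact connected Lie group with center $Z$, and let $H$ be a compact connected Lie group with a homomorphism to $(G\times G)/Z$. Then $H$ acts on $G$ by $(g_1,g_2).g=g_1gg_2^{-1}$. When the action is free, the manifold $M\doteq G\bq H$ is called a \emph{biquotient}. Its Euler characteristic is positive exactly when $G$ and $H$ have the same rank (\cite{Si}), and we always assume this. Then $M$ is simply connected, and by \cite[\S 3]{To} we can take for $G$ a product of simply connected simple groups $G_i$.

Let $\ft=\bigoplus\ft_i$ and $\fs$ be complexified Cartan subalgebras of $G$ and $H$, and let $W=\prod W_i$ and $W_H$ be the Weyl groups. The two sides of the action give linear maps $A,B:\fs\to\ft$. A pair $(g_1,g_2)$ has a fixed point if and only if $g_1$ and $g_2$ are conjugate. Hence the action is free if and only if, for every $w\in W$, the map
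$$D_w\doteq A-wB$$
is an isomorphism from the cocharacter lattice of $H$ onto the coroot lattice of $G$. Set $S\doteq\C[\fs]$ and $R\doteq S^{W_H}$. We call \emph{relations} of $G_i$ the polynomials $f\circ A_i-f\circ B_i$, where $f$ runs over the basic invariants of $W_i$. The relations of all the factors form a regular sequence, generating an ideal $I$ of $R$, and
$$H^*(M,\C)\simeq R/I$$
(see \cite{E2}, \cite{Si}). We use polynomial degrees, which are half the cohomological ones.

Halperin conjectured that the rational Serre spectral sequence of an orientable fibration degenerates whenever the fiber is a simply connected, rationally elliptic space of positive Euler characteristic. By Meier \cite{Me}, this amounts to saying that the cohomology of the fiber has no nonzero derivation of negative degree. The conjecture is known for instance for algebras with at most three generators (\cite{Lu}) and in dimension at most $20$ (\cite{KW}), and it passes from base and fiber to the total space of a fibration (Markl \cite{Ma}). Shiga and Tezuka \cite{ST} proved it for homogeneous spaces, which is the case $B=0$. Belegradek and Kapovitch, who used the same property to obstruct nonnegative curvature on vector bundles, asked for a proof for all biquotients (\cite[Problem 13.1]{BK}). We prove:

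\begin{te}\label{main}
If $G$ and $H$ are connected and have the same rank, every derivation of negative degree of $H^*(G\bq H,\mathbb{Q})$ is zero.
\end{te}

In Section 2 we deal with a simple group $G$. Here one of the maps $A,B$ has rank at most one. This goes back to Eschenburg \cite{E1} (see also \cite{Zi}); we give a proof because we need a purely numerical version, together with a parity statement.

In Section 3 we pass to several factors. Each of them, apart from types $\mathsf{A}_1$ and $\mathsf{B}_2$, has a \emph{large} and a \emph{small} side. The simple factors of $H$ of rank at least $2$ that act on a large side can be arranged in a triangular order. Any other such factor is of type $\mathsf{B}_2$, and it cuts the relations into two otherwise independent sets.

In Section 4 we show that a derivation of negative degree vanishes on the invariants of each simple factor of $H$. For rank one we study its flow, and for the cutting factors we use a trace form. For the others we follow the triangular order and extend the argument of \cite{ST}, which rests on the regularity of the eigenvectors of a Coxeter element. Some Euler classes escape this argument, and are treated last.

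\section{Actions on a simple group}
\subsection{Statements}

In this section $\Phi\subset\ft^*$ is an irreducible root system of rank $r\geq2$, with Weyl group $W$ and Coxeter number $h$. If $\Phi\neq\mathsf{B}_2$, let $\Phi^\circ$ be the set of its long roots, except in type $\mathsf{C}_r$, where we take the short ones. It is irreducible, simply laced and of rank $r$; let $W^\circ$ be its Weyl group. An endomorphism $E$ of $\ft$ is \emph{even} if $\alpha(E\gamma^\vee)\in2\mathbb{Z}$ for all $\alpha,\gamma\in\Phi^\circ$.

Let $A,B:V\to\ft$ be linear maps, with $A-B$ invertible, and identify $V$ with $\ft$ by $A-B$. We call the pair \emph{unimodular} if $\alpha(B\gamma^\vee)\in\mathbb{Z}$ for all roots $\alpha,\gamma$, and
$$\eps(w)\doteq\det(A-wB)=\pm1\quad\mbox{for all }w\in W.$$

\begin{te}\label{simple}
Let $(A,B)$ be unimodular.
\begin{enumerate}
\item One of $A,B$ has rank at most $1$. If $\Phi\neq\mathsf{B}_2$, exactly one of them is even, and it is the only one of rank at most $1$.
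\item Suppose $B$ has rank $1$, and write $By=t(y)\,b$. Then $y\mapsto(Ay,t(y))$ identifies $V$ with
$$\{(x,t)\in\ft\times\C\mid a(x)=\bar a\,t\},$$
where $a\in\ft^*$ takes exactly two values on the orbit $Wb$, and $\bar a$ is their midpoint. Moreover $\Phi$ is classical, and $(a,b)$ is one of the pairs of Section 2.2. If $\Phi\neq\mathsf{B}_2$, then $wB(A-wB)^{-1}$ is even for all $w\in W$.
\end{enumerate}
\end{te}

In the next two lemmas $(A,B)$ is unimodular and $B$ has rank at most $1$. The \emph{kind} of a pair is defined in Section 2.2.

\begin{lem}\label{reg}
Suppose $\Phi\neq\mathsf{B}_2$. Let $y\neq0$ satisfy $f(Ay)=f(By)$ for all invariants $f$ of degree less than $h$. Then $x\doteq Ay$ is regular, unless the pair is of the first kind, of type $\mathsf{A}$, $\mathsf{B}$ or $\mathsf{C}$, with $\bar a=0$. In that case just one positive root $\alpha$ vanishes on $x$, and $a(\alpha^\vee)\neq0$.
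\end{lem}

\begin{lem}\label{half}
The vectors $y$ satisfying $f(Ay)=f(By)$ for all invariants $f$ of degree at most $h/2$ span $V$.
\end{lem}

\subsection{Examples: the classical root systems}

We use the standard coordinates $x_c$, with dual vectors $e_c$. We list, up to scalars, the pairs $(a,b)$ for which $a$ takes two values on $Wb$. A pair is of the \emph{first kind} if $a$ is a coordinate $x_c$, and then $c$ is its \emph{index}. The remaining pairs are of the \emph{second kind}; for them $b$ is a coordinate vector.

\begin{enumerate}
\item \textbf{Case $\mathsf{A}_{n-1}$.} We regard $a$ and $b$ as vectors modulo $(1,\dots,1)$. If one of them had three distinct entries there would be three values. Thus they are indicator vectors of subsets of sizes $k$ and $l$, and there are two values exactly when $\min(k,l,n-k,n-l)=1$.

\item \textbf{Cases $\mathsf{B}_n$, $\mathsf{C}_n$.} Since all sign changes are allowed, for every permutation exactly one product $a_cb_{w(c)}$ is nonzero, and its absolute value is constant. Hence one of $a,b$ has a single nonzero entry, the other is $(\pm1,\dots,\pm1)$, and $\bar a=0$.

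\item \textbf{Case $\mathsf{D}_n$.} The same holds if $a$ or $b$ has a zero entry. Otherwise we can assume that all the products but the last are positive. For $n\geq5$, changing two signs and then two more gives three values. For $n=4$ the products must be proportional to $(1,1,1,-1)$, so $a$ and $b$ are half-spin weights of opposite parity. Thus for $\mathsf{D}_4$, $a$ and $b$ lie in two different minuscule orbits, and by triality we can choose coordinates in which a given pair is of the first kind.
\end{enumerate}

\subsection{Proofs}

We start with two general facts. For arbitrary linear maps $A,B:V\to\ft$ (here $r=1$ is allowed) set
$$U^A\doteq A^*\ft^*,\qquad U^B\doteq B^*\ft^*,\qquad U\doteq U^A+U^B.$$
Let $\omega(w)\in\Lambda^rV^*$ be the pull-back of a volume form by $A-wB$, and let $\omega_k(w)$ be its part of degree $k$ in $B$.

\begin{lem}\label{st}
The $\omega_k(w)$, $w\in W$, span $\Lambda^{r-k}U^A\wedge\Lambda^kU^B$, and the $\omega(w)$ span $\Lambda^rU$. The same holds if $w$ ranges over a coset of $W^\circ$.
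\end{lem}

\begin{proof}
The form $\omega_k(w)$ is the image of $(1\otimes w)\theta_k$, where $\theta_k$ is a nondegenerate tensor in $\Lambda^{r-k}\ft^*\otimes\Lambda^k\ft^*$. By a theorem of Steinberg (\cite[5.1.4]{GP}), the exterior powers of an irreducible reflection representation are irreducible and pairwise non-isomorphic. Hence the group algebra maps onto $\bigoplus_k\mathrm{End}(\Lambda^k\ft^*)$.
\end{proof}

\begin{lem}\label{two}
Two proper subspaces of $\mathbb{Z}\Phi^\circ/2\mathbb{Z}\Phi^\circ$ never cover $\Phi^\circ$.
\end{lem}

\begin{proof}
Let $\lambda,\mu$ be nonzero linear forms modulo $2$. The roots on which $\lambda$ is odd span a $W^\circ$-stable subspace of $\ft^*$, hence all of it. So there are non-orthogonal roots $\alpha,\gamma$ with $\lambda(\alpha)$ and $\mu(\gamma)$ odd. Both forms are odd on one of $\alpha$, $\gamma$, $s_\alpha\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
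Suppose $\Phi\neq\mathsf{B}_2$. For $\alpha,\gamma\in\Phi^\circ$ set $A_{\alpha\gamma}\doteq\alpha(A\gamma^\vee)$, and similarly for $B$. Then
$$\det(s_\alpha A-s_\gamma B)=\det(s_\alpha A-B)\det(A-s_\gamma B)+A_{\alpha\gamma}B_{\gamma\alpha},$$
so $A_{\alpha\gamma}B_{\gamma\alpha}$ is even. Applying Lemma \ref{two} first to $\gamma$ and then to $\alpha$, we see that one of the two maps, say $B$, is even. Then $(A_{\alpha\gamma})$ is congruent to the matrix of Cartan integers, whose rank modulo $2$ is at least $2$.

For $w\in W^\circ$, the map $A-wB=1+(1-w)B$ is an automorphism of the coroot lattice of $\Phi^\circ$. Hence $wB(A-wB)^{-1}$ is even. Let $B'$ be its compression to the plane of a subsystem $\mathsf{A}_2\subseteq\Phi^\circ$. For $u\in W(\mathsf{A}_2)$ we have $\eps(uw)=\eps(w)\det(1+B'-uB')$, and therefore
$$\frac16\sum_{u}\det(u)\,\eps(uw)=\eps(w)\det B'.$$
Now $3\det B'$ is the determinant of a $2\times2$ matrix of even integers, and its absolute value is at most $3$. So all these sums vanish. For $k\geq2$ the sign character of $W(\mathsf{A}_2)$ occurs in the irreducible module $\Lambda^k\ft$; hence the component $\omega_k$ of $\eps$ is zero. By Lemma \ref{st} this component is nonzero for $k=\mathrm{rk}\,B$. Thus $\mathrm{rk}\,B\leq1$.

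If $\Phi=\mathsf{B}_2$ and both maps are invertible, set $N\doteq BA^{-1}$. Then $1+\det(wN)-\mathrm{tr}(wN)$ has constant absolute value. Since $-1\in W$, for each $w$ either $\det(wN)=-1$ or $\mathrm{tr}(wN)=0$. Replacing $N$ by some $wN$ we can suppose $\det N>0$. Then $\mathrm{tr}(wN)=0$ for all rotations $w$, so the real matrix $N$ is symmetric and traceless, which contradicts $\det N>0$.

If $By=a(y)b$, then $\eps(w)=\bar a-a(wb)$ with $\bar a\doteq1+a(b)$, and $a(Ay)=\bar a\,a(y)$. This gives the description of $V$. The entries of $wB(A-wB)^{-1}$ are $\pm\alpha(wb)a(\gamma^\vee)$; as $\alpha,\gamma\in\Phi^\circ$ are conjugate, they are differences of two values of $\eps$, hence even.

It remains to exclude the exceptional types. For $\mathsf{G}_2$ the orbit $Wb$ has at least six points on a circle, so $a$ takes at least three values. The other types contain a subsystem $\mathsf{D}_4$ whose triality is induced by $W$. Replace $a$ and $b$ by conjugates having nonzero projections on its span. These projections must lie, up to scalars, in different minuscule orbits; but triality moves that of $b$ into the orbit of that of $a$.
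\end{proof}

\begin{proof}[Proof of Lemma \ref{reg}]
If $t=0$, all the basic invariants of degree less than $h$ vanish on $x$. Then $x$ is an eigenvector of a Coxeter element for a primitive $h$-th root of unity, hence regular (\cite{Sp}). Suppose $t\neq0$. The invariant of degree $h$ takes different values on $Ay$ and $By$, because every $A-wB$ is invertible.

In type $\mathsf{A}_{n-1}$ the $x_c$ are then the roots of $Q(u)+s$, where $s\neq0$ and $Q$ has the coordinates of $tb$ as roots. Since $Q$ has two distinct roots, it has only one further critical point $u_0$, which is simple and is the only possible multiple root of $Q+s$. We may change $u$ affinely. For the first kind take $Q=(u-1)^l(u+1)^{n-l}$. Then $x_c=0$, so $s=\pm1$. If $u_0$ is a root, it is a rational algebraic integer in $(-1,1)$. Hence $u_0=0$ and $l=n/2$, which is the stated exception. For the second kind take $Q=u^{n-1}(u-n)$; then the sum of some of the $x_c$ is $n/2$. If $u_0=n-1$ is a root, then $s=(n-1)^{n-1}$. Modulo a prime ideal dividing $n-1$ the roots become $1,0,\dots,0$, so $n\equiv0$ or $2$, which is absurd.

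In types $\mathsf{B}_n$ and $\mathsf{C}_n$ we look at the $x_c^2$. For the first kind they are the distinct roots of $(v-t^2)^n-(-t^2)^n$. For the second kind they are, after rescaling, the roots of $v^{n-1}(v-n)+s$ with $s\neq0$. A multiple root would give $x\equiv(\pm1,0,\dots,0)$ as before, against $\sum\pm x_c=0$.

In type $\mathsf{D}_n$, the equality of the Pfaffians forces $t=0$ for the first kind. For the second kind it forces one coordinate to vanish, and the previous argument applies to the other $n-1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{half}]
Let $X$ be the set of these vectors. If $B=0$ it is nonzero and $W$-stable. For $\mathsf{B}_2$ with $B\neq0$ it consists of two lines. In the other cases, let $y\in X$ be as in Lemma \ref{reg}. If $a(\alpha^\vee)=0$, then $\alpha(x)\neq0$ and $(s_\alpha x,t)\in X$. Such coroots span $\ker a$, so the span of $X$ contains the hyperplane $t=0$.

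Suppose that $X$ lies in this hyperplane. By dimension, $\ker a$ then contains a component of the variety $X_0\subseteq\ft$ defined by the basic invariants of degree at most $h/2$. But $X_0$ is irreducible. Indeed the last two coefficients of $\prod(u-x_c)$, respectively of $\prod(u-x_c^2)$, are free on it; the trinomial $u^n+s_1u+s_0$ has monodromy $\mathfrak{S}_n$; and in the second case a loop around $s_0=0$ changes one sign. Being irreducible and $W$-stable, $X_0$ lies in no hyperplane.
\end{proof}

\section{Actions on a semisimple group}
\subsection{From simple groups to semisimple groups}

Let $r_i$ be the rank of $G_i$. For a set $\Sigma$ of factors we put $r(\Sigma)\doteq\sum_{i\in\Sigma}r_i$ and $U_\Sigma\doteq\sum_{i\in\Sigma}U_i\subseteq\fs^*$. Clearly $\dim U_\Sigma\geq r(\Sigma)$. The action is \emph{reduced} if
\begin{enumerate}
\item no simple factor of $H$ acts transitively on a factor $G_i$;
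\item $\dim U_\Sigma>r(\Sigma)$ for every nonempty proper $\Sigma$.
\end{enumerate}
A counterexample to Theorem \ref{main} with $\dim G$ minimal is reduced. Indeed, if the first condition fails, we can drop $G_i$ and replace $H$ by a stabilizer (\cite[Lemma 3.3]{To}). If the second fails, let $N$ be the identity component of the kernel of the action on $G_\Sigma\doteq\prod_{i\in\Sigma}G_i$. By the lattice criterion of Section 1, $H/N$ acts freely on $G_\Sigma$. Then $M$ is a bundle over $G_\Sigma\bq(H/N)$ with fiber $(G/G_\Sigma)\bq N$, and Markl's theorem \cite{Ma} applies. \emph{From now on the action is reduced.} Set
$$Y_\Sigma(w)\doteq\{y\in\fs\mid A_iy=w_iB_iy\ \mbox{ for all }i\notin\Sigma\}.$$
The spaces $Y_i(w)=D_w^{-1}\ft_i$ are the \emph{slices} of $G_i$; they do not depend on $w_i$. If $r_i\geq2$, the pair $(A_i,B_i)$ is unimodular on each of them. For every $\varphi\in\fs^*$ and every root $\alpha$ we have
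\begin{equation}\label{upd}
\varphi D_{s_\alpha w}^{-1}=\varphi D_w^{-1}\pm\varphi(D_w^{-1}\alpha^\vee)\;\alpha\, wBD_w^{-1}.
\end{equation}

Suppose that $G_i$ is not of type $\mathsf{A}_1$ or $\mathsf{B}_2$. By (\ref{upd}), a reflection in another factor changes the matrix $(B_{\alpha\gamma})$ of a slice by an integer matrix of rank at most one. Thus the even side is the same for all slices. Composing with the inversion of $G_i$ if necessary, we assume that it is $B_i$. We call $B_i$ the \emph{small side} and $A_i$ the \emph{large side}. A slice is \emph{twisted} if $B_i$ is nonzero on it; it then has a pair $(a,b)$ and coordinates $(x,t)$ as in Theorem \ref{simple}.

We recall Rado's theorem \cite{Ra}: if subspaces $U_i$ satisfy $\dim U_\Sigma\geq r(\Sigma)$ for all $\Sigma$, one can choose $r_i$ vectors in each $U_i$, all linearly independent. With Lemma \ref{st} it gives the following, for arbitrary linear maps $A_i,B_i$ defined on a common space:
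\begin{equation}\label{rado}
\mbox{if no map $(A_i-w_iB_i)_i$ is onto, then $\dim U_\Sigma<r(\Sigma)$ for some $\Sigma$.}
\end{equation}

\begin{lem}\label{span}
For each $i$, the slices of $G_i$ span $\fs$.
\end{lem}

\begin{proof}
If they lie in a hyperplane, apply (\ref{rado}) to the maps of the other factors, restricted to this hyperplane. We get a nonempty $\Sigma$ with $i\notin\Sigma$ and $\dim U_\Sigma\leq r(\Sigma)$.
\end{proof}

\begin{lem}\label{kind}
Divide the twisted slices of $G_i$ into two nonempty classes. Then there are two slices, one in each class, having proportional $a$ or proportional $b$. In particular, in types $\mathsf{B}_n,\mathsf{C}_n$ $(n\geq3)$ and $\mathsf{D}_n$ $(n\geq5)$ all twisted slices are of the same kind.
\end{lem}

\begin{proof}
Choose $w$ and $w'=s_1\cdots s_mw$ giving slices in different classes, where the $s_k$ are reflections and $m$ is minimal. If $m=1$, the two slices share a hyperplane. Either $B_i$ is nonzero on it, and the vectors $b$ are proportional; or it is $\{t=0\}$ in both, and the forms $a$ are proportional.

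If $m\geq2$, by minimality no $Y_i(s_kw)$ is twisted. Hence each of them meets $Y_i(w)$ in its hyperplane $\{t=0\}$. For $y$ in this hyperplane all the $s_k$ fix $wBy$, so $y\in Y_i(w')$. Again the forms $a$ are proportional.
\end{proof}

\subsection{Theorems}

Let $H_j$ be a simple factor of $H$ of rank at least $2$, with Cartan subalgebra $\fs_j$, and let $\pr_j:\fs\to\fs_j$ be the projection. It cannot act on a factor of type $\mathsf{A}_1$ or $\mathsf{B}_2$. Indeed, in the second case it would be transitive if it acted on one side, and some $D_w$ would be singular if it acted on both. The spaces $U_i^A,U_i^B$ are $W_H$-stable, and they contain $\fs_j^*$ if $H_j$ acts on the corresponding side.

Write $D_w=\sum_\sigma D_\sigma$, where $\sigma$ runs over the sides and $D_\sigma$ is $A_i$ or $-w_iB_i$, and set
$$E_\sigma\doteq\pr_j\,D_w^{-1}D_\sigma|_{\fs_j},\qquad\mbox{so that }\sum_\sigma E_\sigma=1.$$
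Composing one side with an element $g$ of the Weyl group of $H_j$ has the same effect as applying an element of $W$ to it. Hence $\det(1+(g-1)E_\sigma)=\pm1$. Moreover $D_\sigma$ sends the coroots of $H_j$ to the coroot lattice of $G$. Thus \emph{the pair $(1-E_\sigma,-E_\sigma)$ is unimodular for the root system of $H_j$.}

Suppose that $H_j$ acts on the small side $\sigma$ of $G_i$. On a slice of $G_i$ we then have $\pr_j(y)=t(y)\,m$ for some $m\in\fs_j$, with $m=0$ if the slice is not twisted. The image of $E_\sigma$ lies in $\C m$. We say that $H_j$ is \emph{active} on the slice if $m\neq0$; by Lemma \ref{span} this happens for some slice.

\begin{te}\label{home}
Consider the simple factors $H_j$ of rank at least $2$.
\begin{enumerate}
\item If $H_j$ acts on no large side, it is of type $\mathsf{B}_2$.
\item For each of the other $H_j$, choose a factor of $G$ on whose large side it acts, and call it the \emph{home} of $H_j$. These $H_j$ can be ordered so that $H_j$ strictly precedes $H_{j'}$ whenever it acts on the small side of the home of $H_{j'}$.
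\item If $H_j$ has rank at least $3$, it acts on just one large side.
\end{enumerate}
\end{te}

\begin{proof}
If $H_j$ acts only on small sides, every $E_\sigma$ has rank at most $1$. Outside type $\mathsf{B}_2$ they are then all even by Theorem \ref{simple}, which is impossible since their sum is $1$.

Call \emph{frame} a basis of $\fs^*$ whose vectors are each dual to the center or to one simple factor of $H$, and are assigned to the sides as follows: a vector assigned to $A_i$ or $B_i$ lies in $U_i^A$ or $U_i^B$ respectively, and $G_i$ receives $r_i$ vectors. The nonzero terms in the multilinear expansion of $\det D_w$ come from frames, so frames exist. Since $B_i$ has rank at most $1$ on all slices, Lemma \ref{st} shows that a small side receives at most one vector. As $\dim U_i^A\leq r_i$, it follows that
\begin{equation}\label{fr}
\begin{array}{c}\mbox{in every frame, a large side on which $H_j$ acts}\\ \mbox{receives at least $\mathrm{rk}\,H_j-1$ vectors of $\fs_j^*$.}\end{array}
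\end{equation}
This gives the third statement. If the second fails, there is a cycle of distinct factors $H_j$, each acting on the small side of the home of the next. In a frame, move one vector of each $\fs_j^*$ from the large side of its home to the small side of the next home. The result is a frame, and by repeating the operation we contradict (\ref{fr}).
\end{proof}

\begin{te}\label{cut}
Let $H_j$ be of type $\mathsf{B}_2$ and act on no large side. Then the factors of $G$ split into two sets $\Sigma_1,\Sigma_2$ with
$$\dim U_{\Sigma_k}=r(\Sigma_k)+1,\qquad U_{\Sigma_1}\cap U_{\Sigma_2}=\fs_j^*.$$
The relations of $\Sigma_k$ define in $U_{\Sigma_k}^*$ a union of real lines, which span this space. For one value of $k$ each line projects onto the line of a long root in $\fs_j$, and for the other onto the line of a short root.
\end{te}

\begin{proof}
Let $H_j$ act on $G_i$. We claim that, for the slices of $G_i$ on which $H_j$ is active, $m$ is proportional to a root whose length does not depend on the slice. The roots of $H_j$ are among the pull-backs of those of $G_i$. If $G_i$ is simply laced, $b$ is minuscule up to a scalar, so the nonzero values of the roots on $m$ have the same absolute value. This forces $m$ to be proportional to a short root.

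If $G_i$ is of type $\mathsf{B}$ or $\mathsf{C}$, fix a weight of its defining representation having a nonzero restriction $\nu$ to $\fs_j$, and evaluate on $b$ its orbit under the Weyl group of $H_j$. This orbit has at least four elements, and the values have the form $z+\nu(gm)$, symmetric about $z$. For the first kind they are all $\pm1$, so $|\nu(gm)|$ is constant. Then $m$ and $\nu$ are proportional to roots of different lengths. For the second kind all the values vanish, except at most two opposite ones. Then $z=0$, and $m$ and $\nu$ are proportional to roots of the same length. The claim follows from Lemma \ref{kind}.

Accordingly we call $G_i$ long or short. By Theorem \ref{simple}, a nonzero $E_\sigma$ is a projection of rank one whose image and kernel are lines of roots of different lengths. Taking traces, for every $w$ exactly two $E_\sigma$ are nonzero, one on a long and one on a short factor.

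Replace $B_i$ by $B_i(1-\pr_j)$ on all the short factors. Then every $D_w$ becomes singular. By (\ref{rado}) there is a set $\Sigma_2$, containing a short factor and no long one, with $\dim U_{\Sigma_2}\leq r(\Sigma_2)+1$. Symmetrically we get $\Sigma_1$. Set $\phi(\Sigma)\doteq\dim U_\Sigma-r(\Sigma)$. Since $U_{\Sigma_1}\cap U_{\Sigma_2}$ contains $\fs_j^*\oplus U_{\Sigma_1\cap\Sigma_2}$, we have
$$\phi(\Sigma_1\cup\Sigma_2)+\phi(\Sigma_1\cap\Sigma_2)+2\leq\phi(\Sigma_1)+\phi(\Sigma_2)\leq2.$$
As the action is reduced, the first statement follows.

For each $w$, the equations $A_iy=w_iB_iy$, $i\in\Sigma_1$, define a line in $U_{\Sigma_1}^*$. The slices $Y_i(w)$ with $i\in\Sigma_2$ map to this line, and $H_j$ is active on one of them. This determines the projection of the line, and Lemma \ref{span} shows that the lines span. The same holds for $\Sigma_2$.
\end{proof}

We call $H_j$ an \emph{Euler factor} if it has a home $G_0$ such that:
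\begin{enumerate}
\item $G_0$ is of type $\mathsf{B}$, $\mathsf{C}$ or $\mathsf{D}$, and in suitable standard coordinates all its twisted slices are of the first kind;
\item $A_0$ is onto, and the roots of $H_j$ are the $\pm x_c\pm x_{c'}$ with $c<c'\leq p$, for some $p\geq3$.
\end{enumerate}
The other factors of $G$ on which $H_j$ acts are its \emph{neighbours}. By Theorem \ref{home} it acts on their small sides only, and not on the small side of $G_0$.

\begin{lem}\label{vec}
Let $G_l$ be a neighbour of an Euler factor $H_j$.
\begin{enumerate}
\item The slices of $G_l$ on which $H_j$ is active are of the first kind, and for them $m$ is proportional to some $(\pm1,\dots,\pm1)$.
\item The weights of the defining representation of $G_l$ restrict on $\fs_j$ to $0$ or $\pm x_c$. In particular, the multiset of their pull-backs to $\fs$ is invariant under all sign changes of $x_1,\dots,x_p$.
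\item If $G_l$ is of type $\mathsf{D}$, all its twisted slices are of the first kind.
\end{enumerate}
For $\mathsf{D}_4$ this holds in a suitable choice of coordinates.
\end{lem}

\begin{proof}
Write $E_0$ and $E_l$ for the operators of the sides on which $H_j$ acts. Solving $x-t\,w_0b=u$, $x_c=0$ in $Y_0(w)$, we find
\begin{equation}\label{e0}
(1-E_0)u=u_c\,(\pm1,\dots,\pm1)
\end{equation}
if $Y_0(w)$ is twisted of index $c\leq p$, and $E_0=1$ otherwise. Compose the small side of each neighbour with an element $g_l$ of the Weyl group of $H_j$. By (\ref{fr}) the determinant is a sum of functions of one $g_l$ each. Since it takes at most two values, at most one of these functions is nonconstant. Thus at most one $E_l$ is nonzero, and it equals $1-E_0$.

On a slice of $G_l$ on which $H_j$ is active, $E_lu=\pm a(w_lB_lu)\,m$. Hence $m$ is as stated, and the conjugates of $a$ restrict on $\fs_j$ to $0$ or $\pm\kappa x_c$, for a constant $\kappa$. Taking differences, the restriction of a root of $G_l$ involves at most two of the $x_c$.

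Suppose that $G_l$ is not of type $\mathsf{D}_4$ and that the slice is of the second kind, say $b=e_1$. The orbit of $b$ under the Weyl group of $H_j$ consists of $2^{p-1}$ vectors $\pm e_k$, whose differences span $B_l\fs_j$. The orthogonal projection of $b$ on this space is $B_lm$. So the restriction to $\fs_j$ of the first coordinate of $\ft_l$ involves all of $x_1,\dots,x_p$. In types $\mathsf{B}$ and $\mathsf{C}$ a root is proportional to this coordinate, a contradiction. In types $\mathsf{A}_{n-1}$ and $\mathsf{D}_n$ we get the same contradiction from the difference with the $k$-th coordinate, if $\pm e_k$ is missing from the orbit. If none is missing, $(2^{p-1},p)$ is $(n,n-1)$ or $(2n,n)$. Then $n=4$ and $G_l$ is of type $\mathsf{A}_3$, so $H_j$ is transitive on it, which is excluded.

So the slice is of the first kind, and the conjugates of $a$ are the nonzero weights of the defining representation. Their restrictions are weights of a representation of $H_j$, whence $\kappa=1$.

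The last statement follows from Lemma \ref{kind}. For $\mathsf{D}_4$, note that $p=3$ and that only one of the three $8$-dimensional representations satisfies the second statement; this fixes the coordinates. On a twisted slice where $H_j$ is not active, $b$ is orthogonal to $B_l\fs_j$, hence a coordinate vector. Such a slice would share neither $a$ nor $b$ with those where $H_j$ is active.
\end{proof}

\begin{te}\label{term}
Let $H_j$ be an Euler factor, and let $\Sigma$ consist of its home $G_0$ and its neighbours. Suppose that $Y_0(w)$ is twisted of index at most $p$. Then there is a neighbour $G_l$ such that $H_j$ is active on $Y_l(w')$ for every $w'$ that agrees with $w$ outside $\Sigma$.
\end{te}

\begin{proof}
All indices below are in $\Sigma$. We say that $\varphi\in\fs^*$ is \emph{odd at $i$} if $\varphi(D_w^{-1}\gamma^\vee)$ is odd for some $\gamma\in\Phi_i^\circ$. Draw an arrow $i\to i'$ if $\alpha\circ B_i$ is odd at $i'$ for some $\alpha\in\Phi_i^\circ$. There are no loops, by Theorem \ref{simple}.

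There are no cycles either. Along a shortest one, Lemma \ref{two} lets us choose successively one root $\alpha_k$ in each factor so that all the numbers $\alpha_k(wBD_w^{-1}\alpha_{k+1}^\vee)$ are odd, the indices being cyclic. Multiplying $w$ by the corresponding reflections multiplies $\det D_w$ by the determinant of a matrix congruent modulo $2$ to the identity plus a cyclic permutation. This determinant is even, which is absurd.

Order $\Sigma$ so that $i\to i'$ implies $i>i'$. Let $\varphi$ be integral on all the $D_w^{-1}\gamma^\vee$, and let $l$ be the largest index at which it is odd. By (\ref{upd}), a reflection in $W^\circ_\Sigma\doteq\prod W_i^\circ$ changes neither $l$ nor the parities of $\varphi D_w^{-1}$ on the coroots of $\Phi_l^\circ$; and a form which is nowhere odd remains so. Applied to the forms $\alpha\circ B_i$, this shows that the order is valid on the whole coset $W_\Sigma^\circ w$.

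Now take $\varphi=x_1$. On a slice of a neighbour, $x_1D_w^{-1}$ is zero if $H_j$ is not active. Otherwise it is, up to sign, the coordinate of $\ft_l$ given by the index of the slice. By (\ref{e0}), $H_j$ is active on some $Y_l(w)$. Each neighbour has an arrow to $0$, because $x_1-x_2$ is odd at $0$. So the largest index at which $x_1$ is odd is a neighbour $l$. For all $w'\in W_\Sigma^\circ w$, $H_j$ is then active on $Y_l(w')$, and the index $c$ of this slice is constant.

Let $z+x_1$ be the pull-back by $B_l$ of a weight of the defining representation, with $z$ vanishing on $\fs_j$, and let $x'_c$ be the $c$-th coordinate of $A_l$. On the slices just described, $z$ is the midpoint of the two values of the nonzero weights, so $x'_c-z$ vanishes. This vanishing is a linear condition on each form $\omega(w'_i)$. By Lemma \ref{st} it therefore holds for all $w'$ that agree with $w$ outside $\Sigma$. If $H_j$ were not active on such a slice, $x'_c-(z+x_1)$ would vanish on it. But this form is a coordinate of $A_l-w_lB_l$ for a suitable $w_l$, and $A_l-w_lB_l$ is invertible on the slice.
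\end{proof}

\subsection{Examples}

\textbf{A cutting factor.} Let $k\geq2$ and $n\geq3$. Let $Sp(2)$ act on one side of $SU(4k)\times Sp(n)$, through $k$ copies of $\C^4$ and through the standard inclusion. Let $SU(4k-1)\times SU(n)$ act on the other side. For an element with a fixed point, the first factor forces its component in $Sp(2)$ to have eigenvalues $(u^{\pm1},1,1)$, and the second forces $u=1$. So the action is free, and $Sp(2)$ is as in Theorem \ref{cut}.

\medskip\noindent
\textbf{An Euler factor.} Let $3\leq p<n$. Let $SO(2p)$ and a diagonal circle act on opposite sides of $SO(2p+1)$. Let them act together on one side of $SO(2n)$, through $\mathbb{R}^{2p}\oplus\C^{n-p}$, with $SO(2n-1)$ on the other side. The action is free, and $SO(2p)$ is an Euler factor. Its Euler class $\eta$ satisfies $\eta\,t^{n-p}=0$, where $t$ is the character of the circle. Thus for $n<2p$ it is annihilated by a nonzero class of smaller degree; this is why Euler classes need a separate argument below.

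\section{Derivations of the cohomology}
\subsection{Statements}

Let $\delta$ be a homogeneous derivation of $R/I$ of negative degree. We lift it to a derivation of $R$ preserving $I$, and we say that $\delta$ \emph{kills} $f$ if $\delta f\in I$. It takes no nonzero constant value, because classes of positive degree are nilpotent; in particular it vanishes on linear forms. A simple factor of $H$ is \emph{live} if $\delta$ does not kill all its invariants. Theorem \ref{main} says that there are no live factors, so it follows from the next four statements.

\begin{te}\label{deg2}
$\delta$ kills the elements of degree $2$. In particular, no factor of rank one is live.
\end{te}

\begin{te}\label{sp2}
A factor of type $\mathsf{B}_2$ acting on no large side is not live.
\end{te}

\begin{te}\label{pont}
Every live factor is an Euler factor, and $\delta$ kills the symmetric functions of its $x_1^2,\dots,x_p^2$.
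\end{te}

\begin{te}\label{eul}
No Euler factor is live.
\end{te}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{deg2}]
We can assume that $\delta$ has degree $-1$ and that $\delta q=\ell$, with $q$ quadratic and $\ell$ linear. Let $h$ be the largest degree of a relation, and set $e\doteq\lfloor h/2\rfloor+1$. We claim that $\ell$ vanishes at every zero of the relations of degree less than $e$. Then $\ell=0$, by Lemmas \ref{half} and \ref{span} applied to a factor with Coxeter number $h$ (if $h=2$ there are no such relations).

Suppose that $\ell$ is nonzero at such a point of $\mathrm{Spec}\,R$. Since $\delta$ is locally nilpotent, the integral curve $\gamma(s)$ through this point is polynomial. Let $\theta$ be the maximum of $\deg_s x(\gamma(s))/\deg x$ over the generators $x$ of $R$. For homogeneous $f$ set
$$\Delta(f)\doteq\theta\deg f-\deg_sf(\gamma(s))\in[0,\infty].$$
As $q(\gamma(s))$ has degree $1$, we have $\theta\geq1/2$.

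The ideal generated by the relations of degree less than $e$ is $\delta$-stable, so these vanish along $\gamma$. We show by induction that a relation $f$ of degree $d\geq e$ satisfies $\Delta(f)\geq e-d/2$. This is clear if $f(\gamma(s))$ is constant. Otherwise write $\delta f=\sum g_kf_k$, where the $f_k$ are relations of degree less than $d$. Integrating, we get
$$\Delta(f)\geq\min_k\Delta(f_k)-(1-\theta)\geq e-\frac{d-1}2-\frac12.$$
Hence $\Delta(f)>0$ for every relation. Then the coefficients of $s^{\theta\deg x}$ in the $x(\gamma(s))$ are the coordinates of a nonzero common zero of all the relations. This is impossible, since $R/I$ is finite-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sp2}]
Let $q_2,q_4$ be basic invariants of this factor, with $q_2$ positive definite. By Theorem \ref{deg2} we must show that $y\doteq\delta q_4$, which has degree at most $3$, is zero in $R/I$. With the notation of Theorem \ref{cut}, let $R_k$ be the ring of $W_H$-invariant polynomials on $U_{\Sigma_k}^*$, and let $C_k$ be its quotient by the relations of $\Sigma_k$. Then
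$$R/I=C_1\otimes_{\C[q_2,q_4]}C_2.$$
Each $C_k$ is a complete intersection, finite and free over $\C[q_2]$. There are constants $\kappa_1\neq\kappa_2$ such that $q_4-\kappa_kq_2^2$ is nilpotent in $C_k$. Thus $u\doteq q_4-\kappa_1q_2^2$ satisfies $u^N=0$ in $C_1$ for some $N$, and is not a zero divisor in $C_2$.

Let $\tau_k:C_k\to\C[q_2]$ be the trace. Let $J$ be the Jacobian of the relations of $\Sigma_1$ with respect to the generators of $R_1$ other than $q_2$. Since $\delta$ kills $q_2$ and the relations, Cramer's rule gives $Jy=0$. By \cite{SS} there is a $\C[q_2]$-linear form $\lambda$ on $C_1$ with $\lambda(Jf)=\tau_1(f)$ for all $f$. The map
$$\mu:C_1\to\C[q_2,q_4]/(u^N),\qquad\mu(f)\doteq\sum_{n<N}\lambda(u^nf)\,u^{N-1-n}$$
is $\C[q_2,q_4]$-linear, and $\mu(Jf)=\tau_1(f)u^{N-1}$. By degree we can view $y$ in $C_1\otimes_{\C[q_2]}C_2$. Applying $\mu\otimes1$ to $Jfy=0$, we obtain
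\begin{equation}\label{tr}
(\tau_1\otimes1)(fy)\in uC_2\quad\mbox{for all }f\in C_1.
\end{equation}
The symmetric statement holds for $\tau_2$.

For $f=1$ the left side of (\ref{tr}) has degree less than $4$, so it is zero. By symmetry $y\in\ker\tau_1\otimes\ker\tau_2$, and both kernels lie in positive degrees. The lines of $\Sigma_k$ are real and span, so $\tau_k(\ell^2)/q_2$ is a positive definite form on the real elements $\ell$ of degree $1$. Take orthonormal bases $\{\ell_n\}$ and $\{\ell'_n\}$ for $k=1,2$. We can write
$$y=\sum\ell_n\otimes v_n+\sum v'_n\otimes\ell'_n,\qquad\tau_2(v_n)=\tau_1(v_n')=0,$$
where the second sum is present only if $y$ has degree $3$. Traces vanish in odd degree, so (\ref{tr}) with $f=\ell_n$ gives $q_2v_n=\kappa u$ for a constant $\kappa$. Since $\tau_2(u)\neq0$, we get $\kappa=0$ and $v_n=0$. In the same way $v'_n=0$.
\end{proof}

For the other two theorems we need to restrict linear equations to the spaces $Y_\Sigma(w)$. Note that $R/I$ embeds in $S/IS$. Fix a set $\Sigma$ of factors and a subset $F$ of their relations. For each $i\notin\Sigma$ choose a parabolic subgroup $W_i'\subseteq W_i$ and an element $u_i\in W_i$. Let $Q$ be the quotient of $S$ by $F$ and by the polynomials
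$$f\circ A_i-f\circ u_iB_i\qquad(i\notin\Sigma,\ f\in\C[\ft_i]^{W'_i}).$$
If all $W_i'=W_i$ and $F$ is as large as possible, $Q=S/IS$.

\begin{lem}\label{fil}
The ring $Q$ has a finite filtration by homogeneous ideals whose quotients are the modules
$$Q_w\doteq\C[Y_\Sigma(w)]/(F),\qquad w\in\textstyle\prod_{i\notin\Sigma}W'_iu_i,$$
each generated in a nonnegative degree. It is induced by the filtration for $F=\emptyset$.
\end{lem}

\begin{proof}
The ring $\C[\ft_i]\otimes_{\C[\ft_i]^{W_i'}}\C[\ft_i]$ is the equivariant cohomology of a flag manifold. The Bruhat decomposition filters it by ideals; the quotients are the coordinate rings of the graphs of the elements of $W_i'$, shifted by their lengths. The equations of the graphs, followed by $F$, form a regular sequence in $S$. Hence the filtration remains exact after pulling back to $S$ and dividing by $F$.
\end{proof}

Given homogeneous elements of $Q$, not all zero, take the smallest ideal of the filtration containing them. Their images in the corresponding $Q_w$ are their \emph{leading terms}. These are not all zero, their degrees are not larger, and they satisfy every homogeneous linear equation over $S$ satisfied by the given elements.

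We will also use that a one-dimensional graded complete intersection is Cohen--Macaulay. So an element of it is zero as soon as it \emph{vanishes at} every point $y\neq0$, by which we mean that it is zero in the local ring at $y$.

\begin{proof}[Proof of Theorem \ref{pont}]
By Theorems \ref{home}, \ref{deg2} and \ref{sp2}, every live factor has a home. We argue by induction along the order of Theorem \ref{home}. Let $G_i$ be the home of a live factor, with Coxeter number $h$; the theorem is known for the live factors acting on its small side. Set $\fk\doteq A_i\fs$. The group $W_H$ acts on $\fk$ as a reflection group, through elements of $W_i$. When $\fk=\ft_i$ is classical, the coordinates fall into blocks on which this group is of type $\mathsf{A}$, $\mathsf{B}$ or $\mathsf{D}$. In that case let $W^+$ be obtained by adding all sign changes in the blocks $\mathsf{D}_p$ with $p\geq3$.

Let $R'$ be $\C[\fk]^{W_H}$ or $\C[\fk]^{W^+}$, and let $\mathcal F\subset R'$ be a set of homogeneous elements of degree at most $h$ killed by $\delta$. \emph{Suppose that, for every slice of $G_i$ and every $y$ in it as in Lemma \ref{reg}, the differentials of $\mathcal F$ span the cotangent space of $\mathrm{Spec}\,R'$ at the image of $x=A_iy$. Then $\delta$ kills $R'$.}

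Indeed, the values of $\delta$ on the generators of $R'$ satisfy in $S/IS$ the linear equations $\delta f=0$, $f\in\mathcal F$. If they are not all zero, take their leading terms for $\Sigma=\{i\}$. The equations have degree less than $h$, so they still hold when the relation of degree $h$ is dropped. By hypothesis the leading terms then vanish at all the points $y$, a contradiction.

By Theorem \ref{deg2} we can always put in $\mathcal F$ the elements of degree at most $2$. We distinguish two cases.

\emph{(a) $G_i$ is not a neighbour of type $\mathsf{D}$ of a live factor.} By induction and Lemma \ref{vec}, $\delta$ kills $f\circ B_i$, hence $f\circ A_i$, for every invariant $f$ of $W_i$. We put the basic ones in $\mathcal F$. We use $W^+$ if $G_i$ is of type $\mathsf{B}$ or $\mathsf{C}$, has a slice of the first kind, and $\fk=\ft_i$. Otherwise we use $W_H$.

The hypothesis holds if $x$ is regular. If not, let $\alpha$ be the root given by Lemma \ref{reg}. The common kernel at $x$ of the differentials of the invariants of $W_i$ is $\C\alpha^\vee$, and $\fk$ is $\ker a$ or $\ft_i$. If $\fk=\ker a$, then $\alpha^\vee\notin\fk$ and the stabilizer of $x$ acts trivially on $\fk$, so the hypothesis holds. Let $\fk=\ft_i$. If $s_\alpha$ belongs to our group, the map to $\ft_i/W_i$ is \'etale at $x$. If it does not, either an invariant linear form is nonzero on $\alpha^\vee$, or $\alpha$ is proportional to a coordinate $x_c$ in a block $\{c,c'\}$ of type $\mathsf{D}_2$. In the latter case the differential of $x_cx_{c'}$ is nonzero on $\alpha^\vee$.

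\emph{(b) $G_i$ is a neighbour of type $\mathsf{D}_n$ of a live factor.} By Lemma \ref{vec} its twisted slices are of the first kind, and $\delta$ kills the first $n-1$ elementary symmetric functions of the $v_k\doteq x_k^2$. We put them in $\mathcal F$. We saw in the proof of Lemma \ref{reg} that $t=0$ at $y$. So, after rescaling, the $v_k$ are the roots of $P(v)\doteq v^n-v$. Let $x_c$ be the zero coordinate.

If $\fk\neq\ft_i$, then $\fk=\{x_c=0\}$; the symmetric functions are local coordinates on it, and we use $W_H$. If $\fk=\ft_i$ we use $W^+$. When $c$ is in no block $\mathsf{D}_p$ with $p\geq3$, the kernel of their differentials is $\C e_c$, and it is detected in degree at most $2$ as in (a). Otherwise the $v_k$ are local coordinates on $\mathrm{Spec}\,R'$, and the kernel is spanned by the vector with entries $1/P'(v_k)$. On it, the sum of the $v_k$ over the block of $c$ has derivative $-1+(p-1)/(n-1)$. This is nonzero, since $p=n$ would give a transitive factor.

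In both cases $\delta$ kills $R'$. So a live factor with home $G_i$ exists only when we used $W^+$, and it is one of the blocks $\mathsf{D}_p$ with $p\geq3$. By Lemmas \ref{kind} and \ref{vec} it is an Euler factor.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eul}]
For a live factor $H_j$, of rank $p_j$, let $\eta_j\doteq x_1\cdots x_{p_j}$ be its Euler class. By Theorem \ref{pont},
\begin{equation}\label{ann}
\eta_j\,\delta\eta_j\in I,\qquad\delta\eta_j\notin I,\qquad\deg\delta\eta_j<p_j.
\end{equation}
Moreover $\delta$ kills the subring $R^+\subseteq R$ of invariants under the sign changes of all the live factors.

Let $G_i$ be the home or a neighbour of a live factor. In type $\mathsf{D}$ let $\xi_i\doteq\pi_i^A-\pi_i^B$ be the difference of the Pfaffians of the two sides. By Lemma \ref{vec}, each of $\pi_i^A,\pi_i^B$ is an element of $R^+$ times a product of classes $\eta_j$. In the other types let $\xi_i$ be the relation of highest degree. Set $n_i\doteq\deg\xi_i$, and let $C_i$ be the quotient of $S$ by all the relations except $\xi_i$. An element of $I$ of degree less than $n_i$ is zero in $C_i$; in particular so is $\delta\xi_i$.

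A point $y\neq0$ of $C_i$ lies in a slice of $G_i$. If the slice is of the first kind, then $t(y)\neq0$, and in types $\mathsf{B},\mathsf{C},\mathsf{D}$ exactly one coordinate of $A_iy$ is zero. If the slice is not twisted, no coordinate of $A_iy$ is zero. From (\ref{ann}) we get:
\begin{equation}\label{easy}
\mbox{if $2p_j\leq n_i$, then $\delta\eta_j$ vanishes at the points of $C_i$ where $\eta_j\neq0$.}
\end{equation}
If $H_j$ acts on $G_i$, then $p_j\leq n_i$, and $2p_j>n_i$ can occur only in type $\mathsf{D}$.

\medskip\noindent
\emph{Claim. If $H_j$ is live with home $G_0$, then $\delta\eta_j$ vanishes at every point $y$ of $C_0$ with $B_0y\neq0$.}

\medskip
We use descending induction along the order of Theorem \ref{home}. First we show that
\begin{equation}\label{nb}
\begin{array}{c}\mbox{for every neighbour $G_l$ of $H_j$,}\\ \mbox{$\delta\eta_j$ vanishes at the points of $C_l$ where $\eta_j\neq0$.}\end{array}
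\end{equation}
By (\ref{easy}) we can assume that $G_l$ is of type $\mathsf{D}$ and $2p_j>n_l$. Then $\pi_l^B=\eta_jd$ with $\deg d<n_l/2$. At such a point all the coordinates of the small side are $\pm t\neq0$. So $d$ is a unit, and $\delta d$ vanishes by (\ref{easy}). The live factors with home $G_l$ come after $H_j$, so $\delta\pi_l^A$ vanishes by induction. Now $\delta\xi_l=0$ gives (\ref{nb}).

Let $y$ be as in the Claim, and let $x_c$ be the zero coordinate of $A_0y$. If $c>p_j$, set $\Sigma\doteq\{0\}$. If $c\leq p_j$, let $\Sigma$ consist of $G_0$ and the neighbours of $H_j$. For $i\notin\Sigma$, let $W_i'$ be the stabilizer of $A_iy$, and choose $u_i$ with $A_iy=u_iB_iy$. Consider the rings $Q$ of Lemma \ref{fil}, where $F$ consists of all the relations of $\Sigma$, or of all but one $\xi_i$. In degrees less than $p_j$ these rings coincide, together with their filtrations.

The map $\ft_i/W'_i\to\ft_i/W_i$ is \'etale at $A_iy$. So the ring $Q$ in which $\xi_0$ is dropped has the same local ring at $y$ as $C_0$. It is therefore enough to show that $\delta\eta_j=0$ in $Q$. Otherwise it has a leading term $v\neq0$ in some $Q_w$, and by construction $y\in Y_\Sigma(w)$.

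If $c>p_j$, the slice $Y_0(w)$ is twisted of index $c$. The equation $\eta_jv=0$ has degree less than $2p_j\leq2r_0-2$, so it holds without the relation of highest degree of $G_0$. At the points of Lemma \ref{reg} only the coordinate $x_c$ is zero, so $\eta_j$ is a unit there. Hence $v=0$.

If $c\leq p_j$, complete $w$ on $\Sigma$ so that $y\in Y_0(w)$. This slice is twisted of index $c$. Let $G_l$ be the neighbour given by Theorem \ref{term}, and drop $\xi_l$. Every nonzero point of $Q_w$ is then a point of $C_l$ lying in a slice on which $H_j$ is active. There $t\neq0$, so $\eta_j\neq0$ by Lemma \ref{vec}. By (\ref{nb}), $\delta\eta_j$ vanishes at all these points, and hence so does its leading term. Again $v=0$, and the Claim is proved.

\medskip
Finally, let $H_j$ be the first live factor, with home $G_0$. No live factor acts on the small side of $G_0$. Let $y\neq0$ be a point of $C_0$ with $B_0y=0$, so that no coordinate of $A_0y$ is zero. If $2p_j\leq n_0$, then $\delta\eta_j$ vanishes at $y$ by (\ref{easy}). Otherwise $G_0$ is of type $\mathsf{D}$, and $\pi_0^A=\eta_jd$ with $\deg d<n_0/2$. Here $d$ is a unit at $y$ and $\delta d$ vanishes at $y$, by (\ref{easy}). Since $\delta\pi_0^A=\delta\pi_0^B=0$ in $C_0$, again $\delta\eta_j$ vanishes at $y$.

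Together with the Claim, this shows that $\delta\eta_j=0$ in $C_0$. Hence $\delta\eta_j\in I$, contradicting (\ref{ann}).
\end{proof}

Thus $\delta$ kills the characters of $H$ and the invariants of all its simple factors. These generate $R$, so Theorem \ref{main} is proved.

\end{document}
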